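\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{proposition}{section}
\numberwithin{corollary}{section}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Eis}{\Pi_{\mathrm{Eis}}}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\title[A rate in QUE for half-integral weight Maa{\ss} forms]{An unconditional rate in Quantum Unique Ergodicity for half-integral weight Maa{\ss} forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

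\begin{abstract}
We prove unconditionally that the mass of every Hecke Maa{\ss} cusp form of fixed half-integral weight and fixed level equidistributes with error $O((\log\log t)^2/\sqrt{\log t})$, where $t$ is the spectral parameter. Lester and Radziwi\l\l{} obtained a smaller logarithmic saving, for Kohnen's plus space of level $4$, under the Generalized Riemann Hypothesis. The main step is to show that a half-integral weight Hecke eigenfunction cannot concentrate on a union of geodesic tubes of small total volume.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Quantum Unique Ergodicity}
The Quantum Unique Ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS} predicts that the mass of Laplace eigenfunctions on a negatively curved manifold equidistributes as the eigenvalue grows. For Hecke Maa{\ss} cusp forms on the modular surface this was proved by Lindenstrauss \cite{Li2} and Soundararajan \cite{So}, with no rate of convergence. A rate was recently found by Huang \cite{Hu}, Thorner \cite{Th} and Zenz \cite{Ze}, independently. Huang's error term is $O((\log t)^{-1/50})$, where $t$ is the spectral parameter. The proofs in \cite{Hu,Ze} follow Holowinsky and Soundararajan \cite{HS}, and so depend on Watson's formula and on the multiplicativity of the Fourier coefficients.

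Neither tool is available in half-integral weight. Lester and Radziwi\l\l{} \cite{LR} nevertheless proved QUE in Kohnen's plus space of level $4$, for both holomorphic and Maa{\ss} forms, assuming the Generalized Riemann Hypothesis (GRH). For Maa{\ss} forms and a fixed incomplete Eisenstein or Poincar\'e series their argument gives the error $O((\log t)^{-25/312+\varepsilon})$. They suggested that ergodic methods might also apply to Maa{\ss} forms, while noting that such methods do not supply a rate. Here we treat Maa{\ss} forms of any level without GRH, and raise the exponent to $\frac12-o(1)$.

\subsection{Half-integral weight Maa{\ss} forms}
\subsubsection{Setting}
Fix $\kappa\in\frac12+\mathbb Z$, a level $q$ divisible by $4$, and a character $\chi$ modulo $q$. A \emph{Maa{\ss} cusp form of weight $\kappa$} is a square-integrable function $g$, cuspidal at every cusp, which satisfies
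\[
g(\gamma z)=\chi(d)\bigg(\overline{\varepsilon_d}\Big(\frac cd\Big)\Big(\frac{cz+d}{|cz+d|}\Big)^{1/2}\bigg)^{2\kappa}g(z),\qquad \gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma_0(q),
\]
and $\Delta_\kappa g=-(\frac14+t^2)g$. Here $\varepsilon_d$ is $1$ or $i$ according as $d\equiv1$ or $3\pmod 4$, and $\Delta_\kappa=y^2(\partial_x^2+\partial_y^2)-i\kappa y\partial_x$. For a prime $p\nmid q$, Shimura's Hecke operator \cite{Sh} has the form
\begin{equation}\label{eq:hecke}
T_{p^2}g(z)=\frac1p\bigg(\sum_{b \bmod p^2}g\Big(\frac{z+b}{p^2}\Big)+\epsilon_p\sum_{a\bmod p}\Big(\frac ap\Big)g\Big(z+\frac ap\Big)+\epsilon_p'\,g(p^2z)\bigg),
\end{equation}
where $\epsilon_p,\epsilon_p'$ are constants of modulus one whose values will play no role. We call $g$ a \emph{Hecke Maa{\ss} cusp form} if $T_{p^2}g=\lambda_pg$ for all $p\nmid q$.

\subsubsection{Results}
Write $Y_q=\Gamma_0(q)\backslash\mathbb H$ and $\dvol=dx\,dy/y^2$.

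\begin{theorem}\label{thm:main}
Let $g$ be a Hecke Maa{\ss} cusp form of weight $\kappa$ and level $q$, with $t\ge100$ and $\iint_{Y_q}|g|^2\dvol=1$. Let $\psi:Y_q\to[-1,1]$ have Lipschitz constant at most $\log t$. Then
\[
\iint_{Y_q}\psi\,|g|^2\dvol=\frac1{\vol(Y_q)}\iint_{Y_q}\psi\dvol+O_{q,\kappa}\bigg(\frac{(\log\log t)^2}{\sqrt{\log t}}\bigg).
\]
\end{theorem}

We may take for $\psi$ a majorant or minorant of an indicator function which differs from it only within distance $1/\log t$ of the boundary. This gives the following.

\begin{corollary}
Let $g$ be as in Theorem \ref{thm:main}. Let $\mathcal D\subset Y_q$ be a fixed compact set with piecewise smooth boundary. Then
\[
\iint_{\mathcal D}|g|^2\dvol=\frac{\vol(\mathcal D)}{\vol(Y_q)}+O\bigg(\frac{(\log\log t)^2}{\sqrt{\log t}}\bigg).
\]
The same holds uniformly for all balls $\mathcal D$ of radius at most $1$. In particular, mass equidistributes in balls of radius $(\log t)^{-1/4+\varepsilon}$ centred in a fixed compact set.
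\end{corollary}

\subsection{Comments on the proof and further work}
We use neither Waldspurger's formula nor measure rigidity. The proof rests on a non-concentration estimate, Theorem \ref{thm:small} below. Its closest predecessor is the work of Bourgain and Lindenstrauss \cite{BL}, who bounded the mass of a single geodesic tube and deduced positive entropy. Theorem \ref{thm:small} treats unions of tubes and is a quantitative form of full entropy. The main inputs are the zero density estimate of Thorner and Zaman \cite{TZ} and a weighted restriction estimate of the kind introduced by Wolff \cite{Wo}.

Two natural goals are not reached. The first is a power saving in $t$. We average the geodesic flow over a time of order $\log t$, and such averages fluctuate by about $(\log t)^{-1/2}$. Up to the factor $(\log\log t)^2$, Theorem \ref{thm:main} is therefore the limit of this approach. The second is to remove GRH from the holomorphic theorem of \cite{LR}. There the mass has no invariance under the geodesic flow, and our argument does not apply.

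\section{Overview of the argument}
\subsection{Reduction to a non-concentration estimate}\label{sec:notation}
Put $G=\SL_2(\mathbb R)$, $X_q=\Gamma_0(q)\backslash G$ and $X=X_1$. These quotients carry their invariant probability measure $m$, and $\|\cdot\|$ is the $L^2$ norm. From now on $x,y$ denote points of such quotients. Let
\[
H=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad V=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\]
and $a_s=e^{sH}$, $n(u)=e^{uU}$, $\bar n(v)=e^{vV}$, $k_\theta=e^{\theta(U-V)}$. The Lie algebra acts by right differentiation, and the Casimir operator is
\[
\Omega=H^2+\tfrac12(UV+VU)=H^2-H+UV.
\]

We write $(z,\theta)$ for $n(\operatorname{Re}z)a_{\log\operatorname{Im}z}k_\theta$. Taking $\theta$ modulo $4\pi$ gives the double cover $\widetilde G$. The function $g(z)e^{i\kappa\theta}$ transforms on the left by a unitary character of the preimage of $\Gamma_0(q)$. By a \emph{Hecke eigenfunction} we mean a smooth function $\phi$ on $\widetilde G$ which transforms by this character, has $\|\phi\|=1$, and satisfies $T_{p^2}\phi=\lambda_p\phi$ in the variable $z$ for all $p\nmid q$. Then $|\phi|$ is a function on $X_q$. Since $T_{p^2}$ is a combination of left translations, it commutes with right translations and with the Lie algebra. The height $\Ht(x)$ of $x=(z,\theta)$ is the maximum of $\operatorname{Im}\sigma z$ over $\sigma\in\SL_2(\mathbb Z)$.

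For $R_1R_2\ge1$, give $G$ the left-invariant Riemannian metric in which $H,U/R_1,V/R_2$ are orthonormal, and let $B_{R_1,R_2}$ be the open unit ball about the identity. When $R_1=R_2=R$ we write $B_R$, and we write $|b|_R$ for the distance from $b$ to the identity. Thus $xB_R$ is a tube of width about $1/R$ around a geodesic segment of bounded length. Balls about the identity are closed under inversion, and the $j$th power of the unit ball is the ball of radius $j$.

Haar measure is $du\,dv\,ds$ in the coordinates $n(u)\bar n(v)a_s$. The structure constants of our frame are bounded, so a ball of radius $r\le10$ has measure $\asymp r^3/(R_1R_2)$. Consequently, for $r'\le r\le4$, the ball of radius $r$ is covered by $O((r/r')^3)$ right translates of the ball of radius $r'$.

\begin{theorem}\label{thm:small}
For every $A\ge1$ there is $C>0$ such that the following holds for $T\ge T_0(A,q)$ and $R=e^T$. Let $\cB\subset X_q$ be a Borel set with $m(\cB B_R)\le T^{-C\sqrt T}$, all of whose points satisfy
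\begin{equation}\label{eq:height}
\Ht(xa_s)\le e^{\sqrt T}\qquad(|s|\le T).
\end{equation}
Then $\int_{\cB}|\phi|^2\,dm\le T^{-A}$ for every Hecke eigenfunction $\phi$.
\end{theorem}

We apply this to a microlocal lift $\phi$ of $g$, whose mass is almost invariant under the geodesic flow up to a time $T\asymp\log t$. It then suffices to bound the mass of the set where the time average of $\psi$ deviates from its mean by a large multiple of $(\log T)^2/\sqrt T$. That set is too large for Theorem \ref{thm:small}. However, the set of points having $\sqrt T$ Hecke neighbours in it is small enough, and this turns out to suffice.

\subsection{Estimating the mass of small sets}
Taking absolute values in \eqref{eq:hecke} bounds $|\lambda_p\phi|$ by the image of $|\phi|$ under an ordinary Hecke operator of integral weight. Average this operator over primes of size $e^{\sqrt T}$. If $|\phi|$ lives on a very small set then its constant component is negligible, and on its cuspidal components we expect the average to cancel. There are two obstacles to turning this into a contradiction.

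First, without GRH the cancellation may fail. It can do so for only $T^{O(\sqrt T)}$ of the relevant eigenvalues of $\Omega$ (Section \ref{sec:L}). In local coordinates an eigenfunction of $\Omega$ has its frequencies near a hyperbola, and this prevents it from concentrating on a suitably thin set (Section \ref{sec:restriction}).

Second, on the continuous spectrum the average is about $1$, even under GRH. Here the Legendre symbol in \eqref{eq:hecke} is essential. It yields a finer inequality for $|\phi|$ (Section \ref{sec:tree}), from which we deduce that one of the averaged operators would have to reach the value $2$ (Section \ref{sec:thin}).

\section{Inequalities on the Hecke tree}\label{sec:tree}
A point of $X_q$ is a lattice in $\mathbb R^2$, up to scaling, with a level structure. For $p\nmid q$ its sublattices of $p$-power index, up to scaling, form a $(p+1)$-regular tree whose vertices are again points of $X_q$. We write $\sim$ for adjacency and $S_j(x)$ for the sphere of radius $j$ about $x$. The neighbours of $(z,\theta)$ are $(pz,\theta)$ and $((z+b)/p,\theta)$ for $b\bmod p$. Put
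\[
A_jf(x)=p^{-j}\sum_{y\in S_{2j}(x)}f(y)\qquad(j=1,2,3),
\]
suppressing $p$ from the notation.

The non-backtracking paths of length $l$ form the homogeneous space $X_{qp^l}$, and each vertex of the path defines a $G$-equivariant covering map to $X_q$. An integral over paths may therefore be computed from any one of the vertices, and is unchanged by reversing the paths. In particular $A_j$ is self-adjoint, with norm at most $2p^j$. Also
\begin{equation}\label{eq:square}
A_1^2=A_2+(1-1/p)A_1+(1+1/p).
\end{equation}

Given $o\sim x$ and a set $\cY$ of neighbours of $o$ with $x\notin\cY$, define
\[
\mathcal L_{o,\cY}f(x)=\frac{p-|\cY|}p\sum_{y\sim o}f(y)+\sum_{y\in\cY}\bigg(|\lambda_p|f(y)+\frac1p\sum_{\substack{x'\in S_2(y)\\ x'\not\sim o}}f(x')\bigg).
\]
Call a continuous function $f\ge0$ on $X_q$ or $X$ \emph{admissible} if, for all $p\nmid q$ and all $x,o,\cY$,
\begin{equation}\label{eq:adm}
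|\lambda_p|f(x)\le A_1f(x)\qquad\text{and}\qquad f(x)\le\mathcal L_{o,\cY}f(x).
\end{equation}

\begin{lemma}\label{lem:adm}
If $\phi$ is a Hecke eigenfunction then $|\phi|$ is admissible. Admissibility is preserved by right translation, by quadratic means of right translates, and by taking the quadratic mean over the fibres of $X_q\to X$.
\end{lemma}

\begin{proof}
The first inequality in \eqref{eq:adm} is immediate from \eqref{eq:hecke}. For the second we suppress $\theta$. As $\Gamma_0(q)$ is transitive on $\mathbb P^1(\mathbb F_p)$, we can choose the representative of $x$ so that $x=p^2z$ and $o=pz$. The other neighbours of $o$ are $y_b=z+b/p$ for $b\bmod p$. Put
\[
s_b=\frac1p\bigg(\epsilon_p\sum_{a\bmod p}\Big(\frac ap\Big)\phi(y_{a+b})+\epsilon_p'\phi(x)\bigg).
\]
The Legendre symbol has mean zero, so $\sum_bs_b=\epsilon_p'\phi(x)$. If $y_b\notin\cY$ we use $|s_b|\le p^{-1}\sum_{y\sim o}|\phi(y)|$. If $y_b\in\cY$ we use the eigenvalue equation at $y_b$, which reads
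\[
s_b=\lambda_p\phi(y_b)-\frac1p\sum_{b'\bmod p^2}\phi\Big(\frac{y_b+b'}{p^2}\Big).
\]
Summing over $b$ gives the second inequality.

Right translations and the projection $X_q\to X$ carry trees isomorphically to trees. The right sides of \eqref{eq:adm} are linear in $f$ with non-negative coefficients. The remaining claims thus follow from Minkowski's inequality.
\end{proof}

\section{A restriction estimate}\label{sec:restriction}
Let $R$ be large, and put $c=1/30$ and $\ell=R^{-1+c}$. A Borel set $\cS\subset X$ is \emph{$\eta$-thin} (at scale $R$) if for every $x\in X$ both of the sets
\[
\{|u|\le\ell:xn(u)\in\cS\},\qquad\{|v|\le\ell:x\bar n(v)\in\cS\}
\]
have measure at most $\eta\ell$. We write $\Pi_I$ for the spectral projection of $\Omega$ on $L^2(X)$ attached to $I\subset\mathbb R$.

\begin{proposition}\label{prop:restriction}
Let $h\in L^2(X)$ vanish outside an open set $\cS$, where $\cS B_R$ is $\eta$-thin and $\eta\le1$. Suppose that $\|h\|\le1$, and that $\|h(\cdot\,b)-h\|\le\Lambda|b|_R$ for all $b\in G$, with $\Lambda\ge1$. If $I$ is an interval of length at most $R^{3/2}$, or if $I=\{|\omega|>R^{5/2}\}$, then
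\[
\|\Pi_Ih\|^2\ll\Lambda R^{-c}+\eta^{1/4}\log R.
\]
\end{proposition}

We first prove an estimate in the plane. It is a variant of Wolff's theorem on circular means \cite{Wo}, and the bilinear method of proof is that of Erdo\u{g}an \cite{Er}. We give the details because we cannot afford a loss of $K^\varepsilon$. Frequencies $(\xi,\zeta)$ refer to the characters $e^{i(\xi u+\zeta v)}$.

\begin{lemma}\label{lem:plane}
Let $K\ge4$, and let $\Phi\in L^2(\mathbb R^2)$ have Fourier support in $\{1\le\xi<2,\ |\zeta-1/\xi|\le1/K\}$. If $S\subset\mathbb R^2$ has density at most $\eta$ in every horizontal segment of length at least $\sqrt K$, then
\[
\int_S|\Phi|^2\ll\eta^{1/2}(\log K)\|\Phi\|^2.
\]
\end{lemma}

\begin{proof}
Let $\nu_0$ be the power of $2$ in $[K^{-1/2},2K^{-1/2})$. The Whitney decomposition partitions $[1,2)^2$ into products $\alpha_1\times\alpha_2$ of dyadic intervals of a common length $\nu\ge\nu_0$. The distance between $\alpha_1$ and $\alpha_2$ is at most $2\nu$, and is at least $\nu$ unless $\nu=\nu_0$. Writing $\Phi_\alpha$ for the part of $\Phi$ with $\xi\in\alpha$, we have $|\Phi|^2=\sum\Phi_{\alpha_1}\overline{\Phi_{\alpha_2}}$. There are $O(\log K)$ values of $\nu$, and each interval lies in $O(1)$ pairs. By orthogonality it suffices to prove
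\begin{equation}\label{eq:pair}
\int_S|\Phi_{\alpha_1}\Phi_{\alpha_2}|\ll\eta^{1/2}\|\Phi_{\alpha_1}\|\,\|\Phi_{\alpha_2}\|.
\end{equation}

Pick $\xi_0\in\alpha_1$ and apply the shear $(u,v)\mapsto(u-v/\xi_0^2,v)$. This preserves the hypothesis on $S$, and replaces $1/\xi$ by $\gamma(\xi)=1/\xi+\xi/\xi_0^2$. Near $\alpha_1\cup\alpha_2$ we have $\gamma'\ll\nu$ and $\gamma''\asymp1$. Tile the plane by rectangles $Q$ of width $\nu K\ge\sqrt K$ and height $K$, so that $|S\cap Q|\le\eta|Q|$. Choose functions $w_Q$ with $|w_Q|\ge1$ on $Q$, with $\sum_Q|w_Q|^2\ll1$, and with Fourier support in $|\xi|\le1/(10\nu K)$, $|\zeta|\le1/K$. Then $w_Q\Phi_{\alpha_i}$ has Fourier support in
\[
\Sigma_i=\{\operatorname{dist}(\xi,\alpha_i)\le\nu/10,\ \zeta-\gamma(\xi)=O(1/K)\}.
\]

Any translate $\Sigma_2+(\xi_1,\zeta_1)$ meets $\Sigma_1$ in area $O(1/(\nu K^2))=O(1/|Q|)$. For $\nu=\nu_0$ this holds because $|\Sigma_1|\ll\nu_0/K$. For $\nu>\nu_0$ it holds because $\gamma(\xi)-\gamma(\xi-\xi_1)$ has derivative $\gg\nu$ in absolute value on the relevant interval. Plancherel's theorem and Cauchy--Schwarz give
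\[
\big\|w_Q\Phi_{\alpha_1}\overline{w_Q\Phi_{\alpha_2}}\big\|\ll|Q|^{-1/2}\|w_Q\Phi_{\alpha_1}\|\,\|w_Q\Phi_{\alpha_2}\|.
\]
Hence $\int_{S\cap Q}|\Phi_{\alpha_1}\Phi_{\alpha_2}|\ll\eta^{1/2}\|w_Q\Phi_{\alpha_1}\|\|w_Q\Phi_{\alpha_2}\|$. Summing over $Q$ proves \eqref{eq:pair}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:restriction}]
Let $F$ be the average of the right translates of $\Pi_Ih$ by $n(u)\bar n(v)a_s$, taken against a standard smooth bump on $|u|,|v|\le R^{-1-c}$, $|s|\le R^{-c}$. As $\Pi_I$ commutes with translations, $\Pi_IF=F$ and $\|F-\Pi_Ih\|\ll\Lambda R^{-c}$. Thus
\begin{equation}\label{eq:dual}
\|\Pi_Ih\|^2=\langle\Pi_Ih,h\rangle\le\|1_{\cS}F\|+O(\Lambda R^{-c}).
\end{equation}
Derivatives of $F$ can be moved on to the bump, where up to sign $U,H,V$ act by
\[
\partial_u,\qquad u\partial_u-v\partial_v+\partial_s,\qquad-u^2\partial_u+(1+2uv)\partial_v-2u\partial_s.
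\]
So applying a product of $j\le2$ of the operators $H,U/R,V/R$ to $F$ gives a function of norm $O(R^{jc})$. If $I=\{|\omega|>R^{5/2}\}$ then $\|F\|\le R^{-5/2}\|\Omega F\|\ll R^{-c}$, and we are done. Otherwise fix $\omega\in I$, so that $\|(\Omega-\omega)F\|\le R^{3/2}$.

Fix a real smooth $w$ supported in $[-1,1]$ with $\int w^2=1$. For $x\in X$ put
\begin{align*}
\Phi_x(u,v)&=w(u\sqrt R)\,w(v\sqrt R)\,F(xn(u)\bar n(v)),\\
S_x&=\{(u,v):|u|,|v|\le R^{-1/2},\ xn(u)\bar n(v)\in\cS\}.
\end{align*}
In the norm $\|\Phi\|_*^2=R\int_X\|\Phi_x\|^2\,dm(x)$ we have $\|\Phi\|_*\le1$ and $\|1_S\Phi\|_*=\|1_{\cS}F\|$.

The set $S_x$ has density $O(\eta)$ in every vertical segment of length at least $\ell$, by thinness. The same is true of horizontal segments, because for $|u|\le\ell$ and $|v|\le R^{-1/2}$,
\[
n(u)\bar n(v)=\bar n(v)n(u)\begin{pmatrix}1+uv+u^2v^2&u^2v\\-uv^2&1-uv\end{pmatrix}\in\bar n(v)n(u)B_R.
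\]
On $F(xn(u)\bar n(v))$ the derivatives $\partial_v$ and $\partial_u$ act as $V$ and $U+2vH-v^2V$. Since $UV=\Omega-H^2+H$, our bounds for the derivatives of $F$ give
\begin{equation}\label{eq:pde}
\|\partial_u\Phi\|_*+\|\partial_v\Phi\|_*\ll R^{1+c},\qquad\|(\partial_u\partial_v-\omega)\Phi\|_*\ll R^{3/2+c}.
\end{equation}

We split the frequencies into three classes. Those with $\max(|\xi|,|\zeta|)>R^{1+2c}$ or $|\xi\zeta+\omega|>R^{3/2+2c}$ contribute $O(R^{-c})$ to $\|1_S\Phi\|_*$, by \eqref{eq:pde}.

Of the rest, those with $|\xi|\le1/\ell$ or $|\zeta|\le1/\ell$ contribute $O(\eta^{1/2})$. Indeed, a function $\varphi$ of one variable with frequencies in $[-1/\ell,1/\ell]$ satisfies $|\varphi|^2\ll|\varphi|^2*\ell^{-1}(1+|\cdot|/\ell)^{-2}$. We apply this on horizontal lines to the part with $|\xi|\le1/\ell$, and on vertical lines to the other part.

If any frequencies remain, then $|\omega|\ge\frac12R^{2-2c}$. Divide them into $O(\log R)$ ranges $1\le\xi/\xi_0<2$ with $|\xi_0|\le R^{1+2c}$. In the variables $\xi'=\xi/\xi_0$ and $\zeta'=-\xi_0\zeta/\omega$ we have $|\zeta'-1/\xi'|\le2R^{-1/2+4c}\le1/K$, where $K=R^{6c}$. A horizontal segment of length $\sqrt K$ in the rescaled plane comes from one of length $\sqrt K/|\xi_0|\ge\ell$, so Lemma \ref{lem:plane} applies. By Cauchy--Schwarz these ranges together contribute $O(\eta^{1/4}\log R)$. Inserting the three bounds in \eqref{eq:dual} finishes the proof.
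\end{proof}

\section{A lemma on $L$-functions}\label{sec:L}
Let $0<\delta<1$, let $T$ be large in terms of $\delta$, and put $R=e^T$ and $N=e^{\sqrt T}$. Fix a non-zero smooth $w\ge0$ supported in $[1,2]$. We write $\E_p$ for the average over primes with weights proportional to $w(p/N)\log p$. On $L^2(X)$ define
\[
P_j=\E_pA_j\qquad(j=1,2,3),
\]
and define $P_1'$ like $P_1$ with $N^\delta$ in place of $N$. Let $\Eis$ be the orthogonal projection on the continuous spectrum. All these operators commute with each other and with $\Omega$.

\begin{lemma}\label{lem:spectral}
There is a set $\mathcal E\subset\mathbb R$, the union of $\{|\omega|>R^{5/2}\}$ and of $T^{O_\delta(\sqrt T)}$ intervals of length at most $R^{3/2}$, with the following property. On the kernel of $\Pi_{\mathcal E}$, each of
\[
P_1,\qquad P_1',\qquad P_2,\qquad P_1P_3P_1
\]
differs from $\Eis$ by an operator of norm $O(1/T)$.
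\end{lemma}

We use the following known results.
\begin{enumerate}
\item[(i)] Let $\pi$ be a cuspidal representation of $\operatorname{PGL}_2$ over $\mathbb Q$ of level one. Then $\Sym^2\pi$ and $\Sym^4\pi$ are automorphic \cite{GJ,Ki}. They are cuspidal by the criteria of \cite{GJ,KS}, as $\mathbb Q$ has no non-trivial finite order character unramified at every prime. At any level, the Satake parameters at an unramified prime $p$ have modulus at most $p^{7/64}$ \cite[Appendix 2]{Ki}.
\item[(ii)] (Thorner--Zaman \cite[Theorem 1.2]{TZ}.) Let $\pi'$ range over the unitary cuspidal representations of $\operatorname{GL}_n$ over $\mathbb Q$ with finite order central character and analytic conductor at most $Q$. For $W\ge1$, the total number of zeros $\beta+i\gamma$ of the $L(s,\pi')$ with $\beta>1-\alpha$ and $|\gamma|\le W$ is $\ll_n(QW)^{c_n\alpha}$, where $c_n$ depends only on $n$.
\item[(iii)] (Soundararajan--Thorner \cite[Lemma 2.3]{ST}.) For such a $\pi'$ of level one, $\sum_{p\le Y}|\lambda_{\pi'}(p)|^2(\log p)/p\ll_n\log(2QY)$.
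\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:spectral}]
The space $L^2(X)$ is the sum of the constants, the cuspidal representations of level one (Maa{\ss} and holomorphic), and the continuous spectrum. On a representation with normalized Hecke eigenvalues $\lambda(n)$, the operator $A_j$ acts by $\lambda(p^{2j})-\lambda(p^{2j-2})/p$. We put $0$ in $\mathcal E$, which removes the constants. Let $\alpha=2\log T/(\delta\sqrt T)$ and let $M\in\{N,N^\delta\}$, so that $M^{-\alpha}\le T^{-2}$.

Suppose that $\pi$ is cuspidal with Casimir eigenvalue $|\omega|\le R^{5/2}$. Its lifts have conductor $R^{O(1)}$, and each of them determines $\omega$. We put $\omega$ in $\mathcal E$ if $L(s,\Sym^2\pi)$ or $L(s,\Sym^4\pi)$ has a zero with $\beta>1-\alpha$ and $|\gamma|\le T$. By (ii) this happens for $O(R^{O(\alpha)})=T^{O_\delta(\sqrt T)}$ values of $\omega$.

For every other $\pi$, and for $j=1,2$, the explicit formula gives
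\[
\sum_p\lambda(p^{2j})w(p/M)\log p=-\sum_\rho\widetilde w(\rho)M^\rho+O(M^{19/20}+T)\ll M/T.
\]
Here $\widetilde w$ is the Mellin transform, $\rho$ runs over the non-trivial zeros of $L(s,\Sym^{2j}\pi)$, and higher prime powers were bounded by (i). In the last step we used the rapid decay of $\widetilde w$, and the fact that $O(T+\log(2+|u|))$ zeros satisfy $|\gamma-u|\le1$. So $P_1,P_1',P_2$ act on $\pi$ by $O(1/T)$. Since $\lambda(p)$ is real, comparing degrees of polynomials shows that the eigenvalue of $A_3$ is $O(1+\lambda(p^4)^2)$. By (iii), $P_3$ acts by $O(T)$. Hence $P_1P_3P_1$ acts by $O(1/T)$.

On the Eisenstein series with $\omega=-\frac14-r^2$ we have $\lambda(p^{2j})=\sum_{|l|\le j}p^{2ilr}$. For $|r|\le R^{5/4}$ we put $\omega$ in $\mathcal E$ if, for some $1\le|l|\le3$, the number $2lr$ is within $T$ of $0$ or of the ordinate of a zero of $\zeta(s)$ with $\beta>1-\alpha$. By (ii) with $n=1$, this adds $T^{O_\delta(\sqrt T)}$ intervals, each of length $O(TR^{5/4})$. For the remaining $r$ the explicit formula for $\zeta(s)$ shows, as above, that the averages of $p^{2ilr}$ with $1\le|l|\le3$ are $O(1/T)$. Thus $P_1,P_1',P_2,P_3$ all act by $1+O(1/T)$.
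\end{proof}

\section{The mass of thin sets}\label{sec:thin}
We keep the notation $R=e^T$, $N=e^{\sqrt T}$, and write $B=B_R$. Theorem \ref{thm:small} will follow by iterating the next result.

\begin{proposition}\label{prop:thin}
For every $A\ge1$ there is $C>0$ such that the following holds for $T\ge T_0(A,q)$. If $f_0$ is admissible on $X$ with $\|f_0\|=1$, and $\cB\subset X$ is a Borel set for which $\cB B^3$ is $T^{-C\sqrt T}$-thin, then $\int_{\cB}f_0^2\,dm\le T^{-A}$.
\end{proposition}

The heart of the proof is the following lemma, which deals with the continuous spectrum.

\begin{lemma}\label{lem:core}
There is an absolute constant $\delta>0$ such that, for large $T$, no Borel functions $0\le h^-\le h$ on $X$ have all of the following properties:
\begin{enumerate}
\item[(a)] $\|h\|=1$ and $\|h-h^-\|\le\delta$;
\item[(b)] $|\lambda_p|h^-(x)\le A_1h(x)$ and $h^-(x)\le\mathcal L_{o,\cY}h(x)$, for all $p\in[N,2N]$ and all $x,o,\cY$;
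\item[(c)] $\|\Pi_{\mathcal E}(h^{1+i\tau})\|\le N^{-6}$ for $0\le\tau\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that such functions exist. Implied constants are absolute, and $T$ is large in terms of $\delta$. The operators in Lemma \ref{lem:spectral} have norm $O(N^5)$. So by (c), each such operator $P$ satisfies
\begin{equation}\label{eq:eis}
\|(P-\Eis)h^{1+i\tau}\|\ll1/T\qquad(0\le\tau\le1).
\end{equation}
In particular (a) and (b) give $(1-\delta)\E_p|\lambda_p|\le\langle P_1h,h\rangle\ll1$.

Put $Z=N^{1/4}$, and call $y\in S_2(x)$ \emph{light for $x$} if $h(y)<h(x)/Z$.

\smallskip
\emph{Step 1: light neighbours contribute little.} Let $\mathcal T_p(x)$ be the contribution of the light $y$ to $A_1h(x)$. We claim that
\begin{equation}\label{eq:light}
\E_p\langle\mathcal T_p,h\rangle\ll\delta^2.
\end{equation}
We have
\begin{multline}\label{eq:cos}
\langle P_1h,h\rangle-\langle P_1h^{1+i\tau},h^{1+i\tau}\rangle\\
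=\E_p\int_X\frac1p\sum_{y\in S_2(x)}h(x)h(y)\Big(1-\cos\Big(\tau\log\frac{h(x)}{h(y)}\Big)\Big)dm(x).
\end{multline}
Averaged over $0\le\tau\le2/\log Z$, the last factor is at least $\frac12$ when $y$ is light. So it suffices to show that \eqref{eq:cos} is $O(\delta^2)$ for these $\tau$.

By \eqref{eq:eis} we may replace $P_1$ by $P_1'$, so that now $p\asymp N^\delta$. If $h(x)/h(y)\in[N^{-2\delta},N^{2\delta}]$, the argument of the cosine is at most $16\delta$ in modulus. These pairs contribute $O(\delta^2\langle P_1'h,h\rangle)=O(\delta^2)$. For the other pairs $h(x)h(y)\le N^{-2\delta}(h(x)^2+h(y)^2)$, and they contribute $O(N^{-\delta})$. This proves \eqref{eq:light}.

\smallskip
\emph{Step 2: paths through light vertices recover $h$.} For $F\ge0$ and $o_0\sim x$, let $Q_{o_0}F(x)=p^{-2}\sum F(x')$. The sum is over those $x'\in S_4(x)$ for which the path from $x$ to $x'$ avoids $o_0$ and has its midpoint light for $x$. (Lightness always refers to $h$.) Let $QF=\min_{o_0}Q_{o_0}F$, so that $QF\le A_2F$. We claim that
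\begin{equation}\label{eq:recover}
\E_p\langle(h-Qh)_+,h\rangle\ll\delta.
\end{equation}

Fix $x$ with $h(x)>0$ and $o\sim x$. Let $\sigma_o=\sum_{y\sim o,\,y\ne x}h(y)$, and let $\cY$ be the set of neighbours of $o$ that are light for $x$. Then
\[
h^-(x)\le\frac{2h(x)+\sigma_o}Z+\sum_{y\in\cY}\bigg(|\lambda_p|h(y)+\frac1p\sum_{\substack{x'\in S_2(y)\\x'\not\sim o}}h(x')\bigg).
\]
This is trivial if $\sigma_o>Zh(x)$. Otherwise $p-|\cY|\le Z^2$, so the first term of $\mathcal L_{o,\cY}h(x)$ is at most $Z^2(Z+1)h(x)/p\le2h(x)/Z$, and the inequality follows from (b). Averaging over the $p$ choices of $o\ne o_0$ gives
\[
(h-Qh)_+\le(h-h^-)+Z^{-1}(2h+A_1h)+|\lambda_p|\mathcal T_p.
\]
Since also $\langle(h-Qh)_+,h\rangle\le1$, and $\min(1,s)\le\sqrt s$, we obtain
\[
\langle(h-Qh)_+,h\rangle\le\delta+Z^{-1}\big(2+\langle A_1h,h\rangle\big)+|\lambda_p|^{1/2}\langle\mathcal T_p,h\rangle^{1/2}.
\]
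Now \eqref{eq:recover} follows from \eqref{eq:light} and Cauchy--Schwarz.

\smallskip
\emph{Step 3: $h$ lies almost entirely in the continuous spectrum.} By \eqref{eq:recover} we have $\langle P_2h,h\rangle\ge1-O(\delta)$. So \eqref{eq:eis} gives $\|h-\Eis h\|^2\ll\delta$. Put $F=P_1h\ge0$; then $\|h-F\|\ll\delta^{1/2}$. As $QF\ge Qh-A_2|h-F|$ and $(h-QF)_+\le h$,
\begin{equation}\label{eq:recoverF}
\E_p\|(h-QF)_+\|^2\le\E_p\langle(h-Qh)_+,h\rangle+\langle|h-F|,P_2h\rangle\ll\delta^{1/2}.
\end{equation}
Moreover, Lemma \ref{lem:spectral}, (c) and \eqref{eq:square} give
\begin{equation}\label{eq:upper}
\langle P_3F,F\rangle\le1+O(1/T),\qquad\E_p\|A_1F\|^2\ll1.
\end{equation}

\smallskip
\emph{Step 4: counting paths of length six.} The quantity $\langle A_3F,F\rangle$ is $p^{-3}$ times the integral over $x_0\in X$ of the sum of $F(x_0)F(x_3)$ over non-backtracking paths with successive even vertices $x_0,x_1,x_2,x_3$. Consider the paths in which $x_2$ is light for $x_1$. Computing from the vertex $x_1$, with $o_0$ the vertex between $x_0$ and $x_1$, we see that they contribute at least $\langle A_1F,QF\rangle$. By reversal, the same is true of the paths in which $x_1$ is light for $x_2$. These two families are disjoint. Hence, by \eqref{eq:recoverF} and the second bound in \eqref{eq:upper},
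\[
\langle P_3F,F\rangle\ge2\E_p\langle A_1F,QF\rangle\ge2\langle P_1F,h\rangle-O(\delta^{1/4})=2\|F\|^2-O(\delta^{1/4}).
\]
The right side is $2-O(\delta^{1/4})$. For small $\delta$ this contradicts the first bound in \eqref{eq:upper}.
\end{proof}

From now on $\delta$ is the constant of Lemma \ref{lem:core}.

\begin{proof}[Proof of Proposition \ref{prop:thin}]
Suppose that $\int_{\cB}f_0^2\,dm>T^{-A}$. Let $\varrho(b)$ be the positive multiple of $(1-|b|_R)_+$ with $\int_G\varrho^2=1$, and put
\[
f(x)=\Big(\int_Gf_0(xb)^2\varrho(b)^2\,db\Big)^{1/2}.
\]
Then $f$ is admissible by Lemma \ref{lem:adm}, and $\|f\|=1$. The triangle inequality gives
\[
\|f(\cdot\,b)-f\|\le\|\varrho(b^{-1}\cdot)-\varrho\|_{L^2(G)}\ll|b|_R.
\]

Let $d(x)=\inf\{|b|_R:xb\in\cB\}$ and $\vartheta_0=\min(1,(2-d)_+)$. This function equals $1$ on $\cB B$ and vanishes outside $\cB B^2$, so $\|f\vartheta_0\|^2>T^{-A}$. Define $\vartheta_{i+1}(x)$ to be the maximum of $\vartheta_i$ over all vertices at distance $0$, $2$ or $4$ from $x$, in the trees of all primes $p\in[N,2N]$. There are at most $N^5$ such vertices. Each $\vartheta_i$ satisfies $|\vartheta_i(xb)-\vartheta_i(x)|\le|b|_R$.

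The numbers $\|f\vartheta_i\|^2$ increase with $i$ and lie in $[T^{-A},1]$. So there is $i\ll_A\log T$ with $\|f\vartheta_i\|^2\ge(1-\delta^2)\|f\vartheta_{i+1}\|^2$. Put
\[
h^-=f\vartheta_i/\|f\vartheta_{i+1}\|,\qquad h=f\vartheta_{i+1}/\|f\vartheta_{i+1}\|.
\]
Property (a) holds since $\|h-h^-\|^2\le\|h\|^2-\|h^-\|^2$. Property (b) follows from \eqref{eq:adm}, because $\vartheta_i(x)\le\vartheta_{i+1}(y)$ for every vertex $y$ occurring on the right side.

Finally we apply Proposition \ref{prop:restriction} to $h^{1+i\tau}$, with $\cS=\{\vartheta_{i+1}>0\}$. The map $s\mapsto s^{1+i\tau}$ is $2$-Lipschitz on $[0,\infty)$, so we may take $\Lambda\ll T^A$. The Hecke neighbours of a horocycle segment are horocycle segments of the same length. Hence $\cS B$ is $\eta$-thin with
\[
\eta=N^{5(i+1)}T^{-C\sqrt T}=T^{(O_A(1)-C)\sqrt T}.
\]
Summing over the pieces of $\mathcal E$, we find that
\[
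\|\Pi_{\mathcal E}(h^{1+i\tau})\|^2\ll T^{O(\sqrt T)}\big(T^AR^{-c}+\eta^{1/4}T\big).
\]
This gives (c) if $C$ is large in terms of $A$, contradicting Lemma \ref{lem:core}.
\end{proof}

A set of small measure need not be thin. The part of it that fails to be thin is, however, still small at a coarser scale.

\begin{lemma}\label{lem:split}
Let $0<\eta<1$ and $R'=R^{59/60}$. Every Borel set $\cB\subset X$ is a union of Borel sets $\cB_0,\cB_+,\cB_-$ such that $\cB_0B^3$ is $\eta$-thin and
\[
m(\cB_\pm a_{\pm T/60}B_{R'})\ll\eta^{-1}m(\cB B).
\]
\end{lemma}

\begin{proof}
Let $\mathcal U_+$ be the set of $x$ for which $\{|u|\le2\ell:xn(u)\in\cB B^3\}$ has measure greater than $\eta\ell$. Define $\mathcal U_-$ likewise with $\bar n$. Put $\cB_\pm=\cB\cap\mathcal U_\pm B^3$, and let $\cB_0$ be the rest of $\cB$. Then $\cB_0B^3$ is disjoint from $\mathcal U_\pm$. A segment of length $2\ell$ which meets $\cB_0B^3$ lies in a segment of length $4\ell$ centred at a point of that set. So $\cB_0B^3$ is $\eta$-thin.

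Let $B'=B_{1/\ell,R}\supset B$. If $y\in\cB_+B'$, then $yb_0\in\mathcal U_+$ for some $b_0\in B'^4$. Consider the elements $b=b_0n(u)\bar n(v)a_s$ with $|u|\le2\ell$, $yb_0n(u)\in\cB B^3$, $|v|<1/(2R)$ and $|s|<\frac12$. They lie in $B'^7$, they fill a proportion $\gg\eta$ of it, and they satisfy $yb\in\cB B^4$. Integrating over $y$ gives
\[
\eta\,m(\cB_+B')\ll m(\cB B^4)\ll m(\cB B).
\]
Since $a_{-T/60}B'a_{T/60}=B_{R'}$, this is the required bound for $\cB_+$. The case of $\cB_-$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Replace $\cB$ by its image in $X$, and $|\phi|$ by its quadratic mean $f_0$ over the fibres. This multiplies $m(\cB B_R)$ by $O_q(1)$ and does not decrease the mass of $\cB$. By Lemma \ref{lem:adm}, all right translates of $f_0$ are admissible.

Let $C_1$ be the constant of Proposition \ref{prop:thin} for the exponent $2A+44$. Put $T_j=(59/60)^jT$ and $\eta_j=T_j^{-C_1\sqrt{T_j}}$. Apply Lemma \ref{lem:split} to $\cB$ with the parameters $T_0,\eta_0$. Then apply it to the two sets $\cB_\pm a_{\pm T_0/60}$ with the parameters $T_1,\eta_1$, and continue in this way, translating $f_0$ along with the sets. We stop at the first $j$ with $T_j<\sqrt T$. Then $j\le30\log T$, so at most $2^j\le T^{21}$ thin pieces have been produced. By Proposition \ref{prop:thin} each of them has mass at most $T^{-A-22}$.

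Any set $\cB'$ that remains is contained in $\cB a_s$ for some $|s|\le\sum_iT_i/60\le T$. It satisfies
\[
m(\cB'B_{\exp T_j})\ll_q T^{-C\sqrt T}\prod_{i<j}O(1/\eta_i)\le T^{(O(C_1)-C)\sqrt T}.
\]
On the other hand, the map $b\mapsto xb$ from $B_1$ to $X$ is at most $O(\Ht(x))$-to-one. So by \eqref{eq:height}, every $x\in\cB'$ has $m(xB_{\exp T_j})\gg e^{-3\sqrt T}$. If $C$ is large enough, $\cB'$ must be empty.
\end{proof}

\section{A moment calculation}
We need an exponential moment bound for the geodesic flow that is uniform in congruence covers. The proof adapts the Chernoff bound for expander graphs \cite{Gi}. Put
\[
L=100\log T,\qquad n=\lfloor T/L\rfloor.
\]
Lipschitz constants on quotients of $G$ refer to the metric with $R_1=R_2=1$.

\begin{lemma}\label{lem:moment}
Let $\Gamma'$ be a congruence subgroup of $\SL_2(\mathbb Z)$ containing $-1$. Let $\Psi:\Gamma'\backslash G\to[-1,1]$ have mean zero and Lipschitz constant at most $T^2$. Then, for large $T$ and with an absolute implied constant,
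\[
\int_{\Gamma'\backslash G}\exp\Big(\sum_{0\le i<n}\Psi(xa_{iL})\Big)dm(x)\ll\exp(n\|\Psi\|^2).
\]
\end{lemma}

\begin{proof}
Let $r=T^{-4}$. Consider the random walk $z_{i+1}=z_ik_ia_Lk_i'$. Here $z_0$ has law $m$, the $k_i,k_i'$ are rotations $k_\theta$ with $\theta$ uniform in $[-r,r]$, and all these variables are independent.

This walk stays close to a true orbit. Put $v_{n-1}=0$. Since $a_L\bar n(v)=\bar n(e^{-L}v)a_L$, we can solve successively, for decreasing $i$,
\[
k_ia_Lk_i'\,\bar n(v_{i+1})=\bar n(v_i)\,b_ia_Lb_i',
\]
with $|v_i|\le2r$ and with $b_i,b_i'$ upper triangular and within $O(r)$ of the identity. The points $y_i=z_i\bar n(v_i)$ satisfy $y_{i+1}=y_ib_ia_Lb_i'$. For $s\ge0$, the map $b\mapsto a_{-s}ba_s$ keeps such matrices within $O(r)$ of the identity. Hence $z_i$ is within $O(nr)$ of $y_0a_{iL}$. The point $y_0$ has law $m$, as $v_0$ depends only on the rotations. Since $n^2rT^2\le1$, our integral is $\ll\E\prod_{i<n}e^{\Psi(z_i)}$.

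By Selberg's bound $\lambda_1\ge3/16$ \cite{Se} and by \cite{CHH}, unit vectors $F_1,F_2\in L^2(\Gamma'\backslash G)$ of mean zero which are eigenvectors of the rotations satisfy $|\langle F_1(\cdot\,a_L),F_2\rangle|\ll e^{-L/5}$, with an absolute constant. The squares of the Fourier coefficients of the law of $\theta$ sum to $O(1/r)$. By Cauchy--Schwarz, the transition operator $\mathcal M$ of the walk therefore has norm $\ll e^{-L/5}/r=T^{-16}$ on functions of mean zero.

Let $w=e^{\Psi/2}$, regarded also as a multiplication operator. Then
\[
\|w\mathcal Mw\|\le\int e^\Psi dm+O(T^{-16})\le1+\|\Psi\|^2+O(T^{-16}).
\]
The lemma follows, since $\E\prod_{i<n}e^{\Psi(z_i)}=\langle(w\mathcal Mw)^{n-1}w,w\rangle$.
\end{proof}

\section{The microlocal lift and proof of QUE}
Let $g$ be as in Theorem \ref{thm:main}. We may assume that $t$ is large, and implied constants may now depend on $q$ and $\kappa$. Put $T=\frac1{20}\log t$.

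Smoothing $\psi$ at the scale $T^{-2}$ changes it by $O(1/T)$. After doing this, subtracting the mean and dividing by $2$, we may assume the following. As a function on $X_q$, $\psi$ has mean zero, $|\psi|\le1$, its Lipschitz constant is at most $T^2$, and its second derivatives are $O(T^4)$.

\subsection{The microlocal lift}
The following construction is standard; see Wolpert \cite{Wp} and Lindenstrauss \cite{Li1}.

\begin{lemma}\label{lem:lift}
There is a cuspidal Hecke eigenfunction $\phi$ with $\|H\phi\|,\|U\phi\|,\|V\phi\|\ll t$ such that the measure $d\mu=|\phi|^2dm$ satisfies
\[
\int\psi(xa_s)\,d\mu(x)=\iint_{Y_q}\psi|g|^2\dvol+O(t^{-1/10})\qquad(0\le s\le T).
\]
\end{lemma}

\begin{proof}
Let $\phi_0$ be $g(z)e^{i\kappa\theta}$, normalized to have $\|\phi_0\|=1$. Let $E^\pm=H\pm\frac i2(U+V)$ be the raising and lowering operators. They produce orthonormal cuspidal Hecke eigenfunctions $\phi_j$ of weight $\kappa+2j$, with the same eigenvalues, such that
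\[
E^+\phi_j=ic_j\phi_{j+1},\qquad E^-\phi_{j+1}=ic_j\phi_j,\qquad c_j=\big(t^2+\tfrac14(\kappa+2j+1)^2\big)^{1/2}.
\]
Let $M=\lfloor\sqrt t\rfloor$ and $\phi=M^{-1/2}\sum_{0\le j<M}\phi_j$. Integration by parts gives $\langle\psi\phi_{j+1},\phi_{j+1}\rangle=\langle\psi\phi_j,\phi_j\rangle+O(T^2/t)$. The cross terms vanish because $\psi$ is invariant under rotations. This proves the claim for $s=0$.

In $L^2$ we have $E^\pm\phi=it\phi+O(t^{3/4})$ and $(U-V)\phi=O(M)$. Hence $H\phi-it\phi$, $U\phi$ and $V\phi$ are all $O(t^{3/4})$. Let $\Psi(x)=\psi(xa_s)$, whose derivatives of order at most two are $O(e^{2T}T^4)$. Since $\phi$ is an eigenfunction of $\Omega$,
\[
0=\langle\Omega(\Psi\phi)-\Psi\Omega\phi,\phi\rangle=\langle(\Omega\Psi)\phi+2H\Psi\,H\phi+U\Psi\,V\phi+V\Psi\,U\phi,\phi\rangle.
\]
It follows that $\frac d{ds}\int\psi(xa_s)\,d\mu=\int H\Psi\,d\mu\ll t^{-1/4}e^{2T}T^4$. Integrating in $s$ completes the proof.
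\end{proof}

We also need to control the mass in the cusps. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:cusp}
Let $\phi$ be a cuspidal Hecke eigenfunction with $\|H\phi\|,\|U\phi\|,\|V\phi\|\le t^2$. Then
\[
\int_{\Ht(x)>Y}|\phi|^2\,dm\ll Y^{-1/5}\qquad\big((\log t)^{100}\le Y\le t\big).
\]
\end{lemma}

Apply this with $Y=e^{\sqrt T-1}$ to the translates of the microlocal lift by $a_s$, for integers $|s|\le T$. It shows that the points violating \eqref{eq:height} have $\mu$-measure $O(Te^{-\sqrt T/5})$.

\subsection{Proof of Theorem \ref{thm:main}}
Let $D=C_2\sqrt T\log T$, where $C_2$ is a large constant, and put
\[
S(x)=\sum_{0\le i<n}\psi(xa_{iL}),\qquad\mathcal A=\{x\in X_q:S(x)>2D\}.
\]
We will show that
\begin{equation}\label{eq:goal}
\mu(\mathcal A)\ll1/T.
\end{equation}
Granting this, Lemma \ref{lem:lift} gives $n\iint\psi|g|^2\dvol\le2D+O(1)$. The same holds for $-\psi$, and $D/n\ll(\log T)^2/\sqrt T$. So the theorem follows.

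Let $\mathcal P$ be the set of primes in $[T^2,2T^2]$. For $y\in X_q$ let $\mathcal N(y)$ consist of the vertices at distance $2$ or $4$ from $y$ in the trees of the primes in $\mathcal P$. Then $|\mathcal N(y)|\le T^{10}$. Let $\nu(y)$ be the number of these vertices that lie in $\mathcal A$. Put $J=\lceil\sqrt T\rceil$ and $\cB=\{y:\nu(y)\ge J\}$. We first show that $\cB$ has very small mass.

On a suitable congruence cover $X'$ of $X_q$, the elements of $\mathcal N(y)$ are given by $G$-equivariant maps to $X_q$. Choose $J$ of these maps, $\pi_1,\dots,\pi_J$, and put $\Psi=J^{-1}\sum_j\psi\circ\pi_j$. For $i\ne j$, the lattices $\pi_i(y)$ and $\pi_j(y)$ are related by a cyclic isogeny of fixed degree $d^2$, where $d\ge T^2$ is a product of at most four primes from $\mathcal P$. Such pairs form a single $G$-orbit. Hence $\langle\psi\circ\pi_i,\psi\circ\pi_j\rangle$ is the inner product of $\psi$ with its average over the cyclic isogenies of degree $d^2$. By the bound on Satake parameters in Section \ref{sec:L}, this is $O(d^{-25/32})=O(1/T)$. Therefore $\|\Psi\|^2\le2/J$.

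By Lemma \ref{lem:moment} and Markov's inequality, the set of $y\in X'$ with $S(\pi_j(y))>D$ for all $j\le J$ has measure $O(e^{-D+2n/J})$. There are at most $T^{10J}$ choices of the maps. So the set $\cB'\subset X_q$ of points $y$ such that $S>D$ on at least $J$ elements of $\mathcal N(y)$ satisfies
\[
m(\cB')\le T^{(O(1)-C_2)\sqrt T}.
\]

Let $R=e^T$. For $0\le s\le T$ we have $|a_{-s}ba_s|_1\le|b|_R$. So translation by $b$ with $|b|_R<T^{-3}$ changes $S$ by at most $1$, and maps $\cB$ into $\cB'$. The covering property in Section \ref{sec:notation} gives $m(\cB B_R)\ll T^9m(\cB')$. If $C_2$ is large enough, Theorem \ref{thm:small} with $A=10$ applies to the set of points of $\cB$ that satisfy \eqref{eq:height}. Together with the bound in the cusps, this gives $\mu(\cB)\ll T^{-10}$.

It remains to pass from $\cB$ to $\mathcal A$. For every $p\in\mathcal P$ we have $|\phi|\le A_1|\phi|+A_2|\phi|$. If $|\lambda_p|\ge1$, this follows from the first inequality in \eqref{eq:adm}. If $|\lambda_p|<1$, it follows from the second, on taking $|\cY|=p$ and averaging over $o$. By Cauchy--Schwarz, and summing over $p$,
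\[
|\mathcal P|\,|\phi(x)|^2\ll\sum_{y\in\mathcal N(x)}|\phi(y)|^2.
\]
We integrate this over $x\in\mathcal A$ and use the self-adjointness of the Hecke operators. This yields
\[
|\mathcal P|\,\mu(\mathcal A)\ll\int\nu\,d\mu\le J+T^{10}\mu(\cB)\ll\sqrt T.
\]
Since $|\mathcal P|\gg T^2/\log T$, this proves \eqref{eq:goal}, and with it Theorem \ref{thm:main}.\qed

\section{Appendix: Proof of Lemma \ref{lem:cusp}}
The idea of using the Hecke relations to compare the mass high in a cusp with the mass lower down is due to Soundararajan \cite{So}. See also de Faveri and Shem-Tov \cite{FS}. In our range of $Y$ a simple version suffices.

Let $\sigma\in\widetilde G$ lie above an element of $\SL_2(\mathbb Z)$, and put $\phi^\sigma=\phi(\sigma\,\cdot)$. The theta multiplier lifts $\Gamma(q)$ to a subgroup $\Gamma(q)^*$ of $\widetilde G$, which fixes $\phi$ and is normalized by $\sigma$. Let $p\equiv1\pmod q$. If $a$ and $b$ in \eqref{eq:hecke} are taken divisible by $q$, then $T_{p^2}$ is the operator attached to a double coset of $\Gamma(q)^*$. The image of this double coset in $G$ consists of all matrices in $\SL_2(\mathbb Z[1/p])$ that are congruent to $1$ modulo $q$ and have denominator exactly $p$. This set is normalized by $\SL_2(\mathbb Z)$, so conjugation by $\sigma$ changes the operator at most by a sign. Thus $\phi^\sigma$ is also an eigenfunction of it, with eigenvalue $\lambda$, say.

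By cuspidality we can write $\phi^\sigma(u+iv,\theta)=\sum_{l\ne0}W_l(v,\theta)e^{2\pi ilu/q}$. Put
\[
M_l(Y)=\int_Y^\infty\int_0^{2\pi}|W_l(v,\theta)|^2\,d\theta\,\frac{dv}{v^2},
\]
so that $\sum_lM_l(1)\ll1$. It suffices to prove that $\sum_lM_l(Y)\ll Y^{-1/5}$ for each of finitely many $\sigma$. The operator $v\partial_u$ is a combination of $H,U,V$ with bounded coefficients. Hence $\sum_ll^2M_l(1)\ll t^4$, and the terms with $|l|>t^3$ contribute $O(t^{-2})$.

Suppose that $p\nmid l$. Comparing the $l$th and the $lp^2$th Fourier coefficients in the eigenvalue equation gives
\[
pW_{lp^2}(v/p^2,\theta)=\lambda'W_l(v,\theta),\qquad p^2W_{lp^4}(v/p^4,\theta)=(\lambda\lambda'-\epsilon_p')W_l(v,\theta),
\]
where $|\lambda'-\lambda|=p^{-1/2}$ by the evaluation of the Gauss sum. As $p\ge5$, at least one of $|\lambda'|$ and $|\lambda\lambda'-\epsilon_p'|$ is at least $\frac12$. For $p\le Y^{1/4}$ it follows that
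\[
M_l(Y)\le4M_{lp^2}(1)+4M_{lp^4}(1).
\]

Sum this over $0<|l|\le t^3$ and over the primes $p\le Y^{1/4}$ with $p\equiv1\pmod q$ and $p\nmid l$. Since $l$ has $O(\log t)$ prime factors, each $l$ occurs on the left with $\gg Y^{1/4}/\log Y$ primes. For the same reason, each index occurs on the right $O(\log t)$ times. Therefore
\[
\sum_{0<|l|\le t^3}M_l(Y)\ll(\log t)^2Y^{-1/4}\le Y^{-1/5},
\]
which proves the lemma.\qed

\end{document}
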